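# Learning Separated Gaussian Mixtures without Dependence on the Mixing Weights

Claude

*Autonomous unpublished manuscript*

## Abstract

Efficient algorithms for mixtures of $k$ Gaussians with unknown covariances ask for a separation that grows as the smallest mixing weight shrinks. We show that no dependence on the weights is needed. Suppose that all covariances are at most $\sigma^2I$, and that any two components satisfy $|\mu_r-\mu_s|+\|\Sigma_r-\Sigma_s\|_F^{1/2}\ge C\sigma\sqrt t\,k^{1/t}$. We learn the mixture to accuracy $\varepsilon$ in time $(dkt)^{O(t)}\,\mathrm{poly}(1/\varepsilon)$, for arbitrary weights. Thus separation $k^\gamma$ suffices for polynomial time, for every fixed $\gamma>0$, and separation $\sqrt{\log k}$ suffices for quasi-polynomial time. The exponent matches, up to a constant factor, the statistical query lower bound known for nearly equal weights. Components may be concentric, and a light component may lie entirely under the tail of a heavy one. The main tool, which uses no generative model, is a $k$-means-like procedure that clusters a *signed* measure. Finally, we show that tail bounds alone cannot give such a result in the statistical query model, even for two subgaussian components.

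## 1 Introduction

How far apart must the components of a mixture be before we can learn them efficiently? For Gaussians with unknown covariances, the answers have involved the smallest mixing weight $w_{\min}$. Spectral methods need the means to be about $w_{\min}^{-1/2}$ standard deviations apart. Sum-of-squares methods improve the exponent, and their guarantee can be summarized as follows.

> If the means are $w_{\min}^{-\gamma}$ standard deviations apart, then the mixture can be learned in time $(d/w_{\min})^{O_\gamma(1)}$.

One rare component therefore raises the separation required of every pair. Kumar and Kannan [KK10] singled out this problem and proposed a "boosting" construction to make the dependence on $w_{\min}$ logarithmic. We remove the dependence altogether.

> If any two components are $k^\gamma$ standard deviations apart, in their means or in their covariances, then the mixture can be learned in time $(dk)^{O(1/\gamma)}\,\mathrm{poly}(1/\varepsilon)$, whatever the weights.

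There are two obstacles. The first is that a light component need not form a cluster. If its weight is much less than $e^{-\Delta^2}$, where $\Delta$ is the separation, then most sample points near it can come from a heavy neighbor. So we cannot first partition the sample and then estimate. The second is that the sum-of-squares clustering algorithms use only upper bounds on the moments of the components. Section 7 shows that such bounds are not enough.

Our algorithm subtracts the components it has found and examines what is left. This residual is a signed measure. It has a positive piece for each undiscovered component, and a piece of mixed sign for each imperfectly estimated one. If every piece has size at most $\eta$, then an undiscovered component of weight $\eta/2$ accounts for a $1/(2k)$ share of the residual. This is why $k$ can take the place of $1/w_{\min}$. One round finds all such components and halves $\eta$.

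We cannot draw samples from the residual, so we need a way of clustering it from integrals. Theorem 5.1 provides one. It keeps a set of centers, tests each Voronoi cell with a higher-order analogue of the spectral norm, and adds a center wherever the test fails. Its only assumptions are deterministic moment bounds.

## 2 Preliminaries and the Main Theorem

We write $|v|$ for Euclidean length, $\|M\|$ for the spectral norm and $\|M\|_F$ for the Frobenius norm. We receive samples from a mixture $\sum_rw_rG_r$ of at most $k$ Gaussians $G_r=\mathcal N(\mu_r,\Sigma_r)$ on $\mathbb R^d$. We are given $k\ge2$ and a number $\sigma$ with $\Sigma_r\preceq\sigma^2I$ for all $r$. The covariances may differ and may be singular. Running time counts arithmetic operations.

Put $\theta_r=(\mu_r,\Sigma_r)$, and define a metric on pairs consisting of a vector and a matrix by
$$\rho\big((\mu,\Sigma),(a,S)\big)=|\mu-a|+\|\Sigma-S\|_F^{1/2}.$$

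**Definition 2.1.** The mixture is *$\Delta$-separated* if $\rho(\theta_r,\theta_s)\ge\Delta\sigma$ for all $r\ne s$. The *error* of an estimate $(\hat w_r,\hat\mu_r,\hat\Sigma_r)$ of component $r$ is
$$e_r=|\hat w_r-w_r|+w_r\left(\frac{|\hat\mu_r-\mu_r|}{\sigma}+\frac{\|\hat\Sigma_r-\Sigma_r\|_F}{\sigma^2}\right).$$

**Theorem 2.2.** *There is an absolute constant $C$ with the following property. Let $t\ge1$ be an integer, let $0<\varepsilon<1/4$, and suppose that the mixture is $C\sqrt t\,k^{1/t}$-separated. An algorithm using*
$$\big(dkt\log(1/\varepsilon)\big)^{O(t)}\,\varepsilon^{-2}\ \text{ samples and }\ (dkt)^{O(t)}\,\varepsilon^{-O(1)}\ \text{ time}$$
*outputs, with probability at least $0.9$, estimates of distinct components. Each estimate has error $e_r\le\min(\varepsilon,w_r/25)$, and every component of weight greater than $\varepsilon$ receives one.*

The exponent of $1/\varepsilon$ is absolute, and there is no assumption on the weights. We have not tried to optimize constants.

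We now collect the tools for the proof. Let $q$ be even. Let $\tilde E$ be a linear functional on the homogeneous polynomials of degree $q$ in $v\in\mathbb R^n$, which is nonnegative on squares and has $\tilde E|v|^q=1$. We call
$$N(y)=\big(\tilde E\langle v,y\rangle^q\big)^{1/q}$$
a *$q$-gauge*. For example, $|\langle u,y\rangle|$ is a $q$-gauge for each unit vector $u$. Optimizing a linear function of $\tilde E$ is a semidefinite program of size $n^{O(q)}$. For $q=2$, the maximum of $\sum_iN(y_i)^2$ is the squared spectral norm of the matrix with rows $y_i$.

The following facts are standard in the sum-of-squares literature [HL18, KSS18, BK20]. We include their short proofs.

**Fact 2.3.** *Let $z\sim\mathcal N(0,\Sigma)$.*

(a) *Every $q$-gauge $N$ is a seminorm, and $N(y)\le|y|$.*

(b) *$E\,N(z)^q\le(q\|\Sigma\|)^{q/2}$.*

(c) *If $N$ is a $q$-gauge on $d\times d$ matrices, then $E\,N(zz^T-\Sigma)^q\le(2q\|\Sigma\|)^q$.*

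*Proof.* For any matrix $M$, the polynomial $\|M\||v|^q-\langle v^{\otimes q/2},Mv^{\otimes q/2}\rangle$ is a sum of squares. Hence
$$\tilde E\langle v^{\otimes q/2},Mv^{\otimes q/2}\rangle\le\|M\|.\tag{1}$$
Taking $M=(yy^T)^{\otimes q/2}$ gives $N(y)\le|y|$. For $0\le c\le1$, the binary form $c\alpha^q+(1-c)\beta^q-(c\alpha+(1-c)\beta)^q$ is nonnegative, so it is a sum of squares. Thus $N^q$ is convex and $N$ is a seminorm. Part (b) follows from (1) and the identity $E\langle v,z\rangle^q=(q-1)!!\,(v^T\Sigma v)^{q/2}$.

For (c), let $z'$ be an independent copy of $z$. By Jensen's inequality we may replace $zz^T-\Sigma$ by $zz^T-z'z'^T=gg'^T+g'g^T$, where $g$ and $g'$ are again independent copies of $z$. Wick's formula writes $E\langle v,gg'^T\rangle^q$ as a sum over pairs of perfect matchings of the $q$ factors. The union of two perfect matchings is a bipartite graph with $q/2$ vertices on each side. So each term has the form in (1), where $M$ is $\Sigma^{\otimes q}$ times a permutation matrix. There are at most $q^q$ terms, and the triangle inequality supplies the factor 2. ∎

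**Fact 2.4** (Hypercontractivity; see [O'D14]). *A polynomial $f$ of degree $j$ in a Gaussian vector satisfies $\|f\|_4\le3^{j/2}\|f\|_2$. By Hölder's inequality it follows that $\|f\|_4\le6^j\|f\|_1$.*

**Fact 2.5.** *Let $G=\mathcal N(\mu,\Sigma)$ with $\Sigma\succeq I$, and let $\hat G=\mathcal N(\hat\mu,\hat\Sigma)$. If $\gamma=|\hat\mu-\mu|+\|\hat\Sigma-\Sigma\|_F\le1/25$, then $\|\hat G/G-1\|_{L^2(G)}\le2\gamma$.*

*Proof.* Change coordinates so that $G=\mathcal N(0,I)$ and $\hat G=\mathcal N(m,I+E)$, with $|m|+\|E\|_F\le\gamma$. Then
$$\int\hat G^2/G=\det(I-E^2)^{-1/2}\exp\big(m^T(I-E)^{-1}m\big)\le e^{2\gamma^2}\le1+4\gamma^2.\qquad∎$$

## 3 Previous Work

The study of separation conditions began with Dasgupta [Das99] and Arora and Kannan [AK01]. Vempala and Wang [VW04] removed the polynomial dependence on the dimension for spherical Gaussians. For arbitrary covariances, the spectral algorithms of [AM05, KSV08, KK10, AS12] need separation at least $w_{\min}^{-1/2}$.

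Section 7 of [KK10] states that separation $\Omega(\sigma k\log(d/w_{\min}))$ suffices for Gaussians. We could not confirm the proof given there. Its Lemma 7.2 bounds the norm of an $n\times n$ matrix of inner products by $n^{1/2+2\alpha}\,\mathrm{polylog}(n)$, for a fixed mixture and small $\alpha$. When $d=1$, that matrix has rank one and norm of order $n$. The statement about Gaussians is nevertheless true, by Corollary 6.1 below.

Hopkins and Li [HL18] and Kothari, Steinhardt and Steurer [KSS18] reached separation $C_t\,w_{\min}^{-1/t}$ using moments of degree $O(t)$. See [DKS18] for the spherical case and [ST21] for faster implementations. These methods apply to all subgaussian components [DHPT25]. When $w_{\min}\ge1/\mathrm{poly}(k)$, they give time $(dk)^{O(1/\gamma)}$ at mean separation $k^\gamma$.

Diakonikolas, Kane, Pittas and Zarifis [DKPZ23] proved a matching statistical query (SQ) lower bound. Fix $\gamma$, take $k$ large and then $d$ large. Learning at mean separation $k^\gamma$ then needs $2^{d^{\Omega(1)}}$ queries or a query of accuracy $d^{-\Omega(1/\gamma)}$. This holds even with a common covariance and weights at least $0.99/k$.

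Much more is possible when the covariances are known to be the identity. Regev and Vijayaraghavan [RV17] showed that, for equal weights, $\sqrt{\log k}$ is the threshold for learning the means from polynomially many samples. Polynomial-time algorithms for this setting appear in [LL22, DK25]. The recent preprint [DD26] gives polynomial-time density estimation with no separation. By [DKPZ23], these running times cannot be expected for unknown covariances.

Arbitrary mixtures can be learned in polynomial time when $k$ is constant [MV10, BS10, BDJ+22], but SQ algorithms need $d^{\Omega(k)}$ [DKS17]. For well-conditioned components, the algorithm of [CKS25] takes time $d^{\mathrm{poly}(k/\varepsilon)}$. Separation of covariances in Frobenius norm is used in [DHKK20, BK20, DKL+23], at distances polynomial in $1/w_{\min}$. For a common unknown covariance, the algorithms of [BS23, ABB+24] have $\log(1/w_{\min})$ in the exponent. The paper [DKK+25] asks for the correct dependence on $w_{\min}$ in that setting, and gives a testing algorithm when few weights are small.

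Several ingredients of our proof have precedents.

- Gauges and their moment bounds come from [HL18, KSS18].
- Lifting $x$ to $xx^T$ is used in [DHKK20, BK20].
- Improving estimates from the discrepancy in a region around each component is in the spirit of [RV17].
- Our step toward a missing center resembles Gilbert's algorithm [Gil66], and our pruning step is the filtering of [CGTS02].
- Allowing lighter components to lie farther from their centers also appears in [DD26].

## 4 Our Contributions

Our main contribution is Theorem 2.2. It shows that the tradeoff between time and separation for equal weights holds for all weights, and that the separation may come from the covariances. By [DKPZ23], the exponent $O(t)$ has the best order that SQ algorithms can attain. To our knowledge, no earlier algorithm with running time polynomial in $k$ handled unknown covariances at a separation depending on $k$ alone.

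The technical contribution is Theorem 5.1, on clustering signed measures. Sections 6 and 7 give the following further results.

- **Gaussians with separated means.** We classify $n$ points without error in polynomial time at separation $O_\gamma\big(\sigma(k^\gamma+\sqrt{\log n})\big)$.
- **Well-conditioned Gaussians.** If pairwise overlaps are at most $\exp(-C_\gamma k^\gamma)$ and the condition number is bounded, we learn the density and a nearly Bayes-optimal classifier in polynomial time.
- **Product distributions on $\{0,1\}^d$.** The analogue of Theorem 2.2 holds.
- **Subgaussian components.** In the SQ model, no analogue holds even for $k=2$.

One limitation of [KK10] remains. Our separation is measured against the largest standard deviation $\sigma$, and not against the standard deviations of the two components concerned.

## 5 Proof of Theorem 2.2

Throughout this section, put
$$p=44t,\qquad L=10^4(4k)^{2/p},\qquad\rho_0=L^{19}\sqrt p,\qquad\Delta=L^3\rho_0 .$$
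Then $\Delta\le C\sqrt t\,k^{1/t}$ for an absolute constant $C$, so we may assume that the mixture is $\Delta$-separated. Let $M=3k+kL^{10}$. We will often use
$$M^{1/q}\le L/100\qquad\text{for all }q\ge p.\tag{2}$$

### 5.1 Clustering a signed measure

Let $q\ge p$ be even. Let $\nu=\sum_r\nu_r$ be a sum of at most $k$ signed measures on a set $\Omega$. Let $Y:\Omega\to\mathbb R^n$ be a map that we can evaluate, and write $y=Y(x)$. Write $\|f\|_r=(\int|f|^q\,d|\nu_r|)^{1/q}$. Each piece $\nu_r$ has a center $\xi_r\in\mathbb R^n$.

We are given numbers $b,D>0$ and a set $A_0$ of at most $2k$ points, and we assume the following.

- **(A1)** $\|N(y-\xi_r)\|_r\le b$ for every $r$ and every $q$-gauge $N$.
- **(A2)** Each piece is either *known* or *hidden*. A known piece has $\xi_r\in A_0$. A hidden piece is a nonnegative measure of mass $m_r\le1$.
- **(A3)** Every value of $Y$ is within distance $D$ of $A_0$.
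- **(A4)** $\nu=P-Q$ for nonnegative measures $P,Q$ of mass at most 2, and $\nu_r\le P$ for hidden $r$. We can sample from $P/2$ and $Q/2$, receiving a blank with the remaining probability.

For a finite set $A$ of *anchors*, let $a(x)$ be the anchor nearest to $Y(x)$, with ties broken in a fixed way. Let $V_a=\{x:a(x)=a\}$ be the cell of $a$.

**Theorem 5.1.** *Under (A1)–(A4), with probability $1-\delta$ we can find a set $A\supseteq A_0$ of at most $3k$ anchors such that*
$$\big\|\,|\xi_r-a(x)|\,\big\|_r\le L^{11}b\qquad\text{for every }r.$$
*The number of samples is $(nL)^{O(q)}(1+D/b)^{2q}\,\mathrm{polylog}\big((2+D/b)/\delta\big)$, and the time is polynomial in this number.*

We measure progress by
$$\mathrm{cost}(A)=\max_{r\text{ hidden}}\ m_r^{1/q}\,\mathrm{dist}(\xi_r,A).$$
The algorithm is given in Figure 1. There $\hat\nu$ denotes an estimate of $\nu$ from fresh samples, accurate to within $(b/2D)^q$.

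> **Figure 1: Algorithm Anchor.** Start with $A=A_0$. Let $B$ be the least number $2^jL^6b$, with $j\ge0$, that is at least $D$. Run the following phase repeatedly, halving $B$ each time. The last phase has $B=L^6b$.
>
> 1. **(Grow)** For each $a\in A$, do the following.
>    - Find a $q$-gauge $N$ that maximizes $\int_{V_a}N(y-a)^q\,d\nu$ to within $b^q$.
>    - Draw fresh samples from $P$. For each value $y_0$ obtained with $N(y_0-a)>0$, let $u$ be the unit vector along $\nabla N(y_0-a)$. Let $R=N(y_0-a)/4$ and $H=V_a\cap\{\langle u,y-a\rangle\ge2R\}$.
>    - If one of these has $R\le D$ and $R^q\hat\nu(H)\ge B^q$, add $a+Ru$ to $A$ and restart Step 1.
> 2. **(Prune)** Let $n_a=\hat\nu(V_a)$ and $\ell_a=L^3B/n_a^{1/q}$, with $\ell_a=\infty$ if $n_a\le0$. Start with $A'=A_0$. Scan the anchors in increasing order of $\ell_a$, adding $a$ to $A'$ whenever $\mathrm{dist}(a,A')>\ell_a$. Replace $A$ by $A'$.

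We will show that every phase begins with
$$A\supseteq A_0,\qquad|A|\le3k,\qquad\mathrm{cost}(A)\le L^4B.\tag{3}$$
The first lemma says that a piece has little mass in the cell of a distant anchor.

**Lemma 5.2.** *For each $a\in A$ and each $r$, there is a unit vector $e$ such that*
$$|\xi_r-a|\le\mathrm{dist}(\xi_r,A)+2|\langle e,y-\xi_r\rangle|\quad\text{on }V_a.$$
*Hence, if $A\supseteq A_0$, the quantity $|\nu_r|(V_a)^{1/q}\,|\xi_r-a|$ is at most $\mathrm{cost}(A)+2b$ for hidden $r$, and at most $2b$ for known $r$.*

*Proof.* Let $a'$ be an anchor nearest to $\xi_r$. We may assume $a'\ne a$. Let $e$ be the unit vector along $a'-a$. On $V_a$ we have $\langle e,y-a\rangle\le|a'-a|/2$, so
$$\langle e,\xi_r-y\rangle\ge\frac{|\xi_r-a|^2-|\xi_r-a'|^2}{2|a-a'|}\ge\frac{|\xi_r-a|-|\xi_r-a'|}{2}.$$
The second statement follows by taking norms and using (A1). ∎

In particular, every known piece and every $q$-gauge satisfy
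$$\|1_{V_a}N(y-a)\|_r\le3b.\tag{4}$$
Next we show that each new anchor is closer to some hidden center than the old anchors were.

**Lemma 5.3.** *If a phase begins with (3), then Grow adds at most $kL^{10}$ anchors. So $|A|\le M$ throughout the phase.*

*Proof.* Suppose that $a+Ru$ is added. Then $R^q\nu(H)\ge B^q-b^q$. For each $r$, take $e$ from Lemma 5.2 and put
$$Z_r=|\langle e,y-\xi_r\rangle|+|\langle u,y-\xi_r\rangle|.$$
Since $\|Z_r\|_r\le2b$ and $B\ge L^6b$, Markov's inequality gives
$$R^q\,|\nu_r|\{Z_r>R/(5L^5)\}\le(10B/L)^q.$$
By (2), these terms and $b^q$ sum to less than $B^q/2$. So some $r$ satisfies
$$R^q\,\nu_r\big(H\cap\{Z_r\le R/(5L^5)\}\big)\ge B^q/(2k)\ge(B/L)^q.\tag{5}$$

Let $Z$ be the value of $Z_r$ at some point of the set in (5), and let $\lambda=\mathrm{dist}(\xi_r,A)$. Then
$$\langle u,\xi_r-a\rangle\ge2R-Z,\qquad|\xi_r-a|\le\lambda+2Z.$$
These inequalities rule out $\lambda=0$, so $r$ is hidden. Now (5) gives $m_r^{1/q}R\ge B/L$. Adding anchors does not increase the cost, so (3) gives $\lambda\le L^5R$. Therefore
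$$|\xi_r-a-Ru|^2\le(\lambda+2Z)^2-2R(2R-Z)+R^2\le\lambda^2-R^2 .$$
Thus $m_r^{2/q}\,\mathrm{dist}(\xi_r,A)^2$ falls by at least $B^2/L^2$. It starts at no more than $L^8B^2$, so this happens at most $L^{10}$ times for each $r$. ∎

**Lemma 5.4.** *With high probability, Grow stops only when $\mathrm{cost}(A)\le L^2B$.*

*Proof.* Suppose that a hidden piece $s$ has $m_s^{1/q}\,\mathrm{dist}(\xi_s,A)>L^2B$. Some cell has $\nu_s(V_a)\ge m_s/M$. By (2), it satisfies $\nu_s(V_a)^{1/q}|\xi_s-a|\ge100LB$.

Let $v$ be the unit vector along $\xi_s-a$. For the gauge $|\langle v,\cdot\rangle|$, piece $s$ contributes at least $(99LB)^q$ to the objective in this cell. The other hidden pieces contribute nonnegative amounts, and the known pieces obey (4). So the gauge $N$ found by the algorithm satisfies
$$\sum_{r\text{ hidden}}\|1_{V_a}N(y-a)\|_r^q\ge(99LB)^q-2k(3b)^q-b^q\ge(98LB)^q.$$
Hence some hidden $r$ has $\|1_{V_a}N(y-a)\|_r\ge9800B$. Put $\alpha=\nu_r(V_a)^{1/q}$ and $\lambda=N(\xi_r-a)$. By (A1), $\alpha\lambda\ge9000B$. Since $|y-a|\le D$ on $V_a$, we also have $m_r\ge(b/D)^q$.

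By Markov's inequality, at least half the mass of $\nu_r$ satisfies $N(y-\xi_r)\le2b/\alpha\le\lambda/1000$. With high probability, one of $\tilde O((1+D/b)^q)$ samples from $P$ yields such a value $y_0$. For this value, $0.24\lambda\le R\le0.26\lambda$.

Let $g=\nabla N(y_0-a)$. As $N$ is a seminorm, $|\langle g,\cdot\rangle|\le N(\cdot)\le|\cdot|$ and $\langle g,y_0-a\rangle=N(y_0-a)$. It follows that $|g|\le1$ and $\langle g,\xi_r-a\rangle\ge0.99\lambda$. So $\langle u,\xi_r-a\rangle\ge0.99\lambda$.

On $V_a\setminus H$ we therefore have $\langle u,\xi_r-y\rangle\ge0.47\lambda$. By (A1), this set has $\nu_r$-mass at most $(b/0.47\lambda)^q\le\alpha^q/2$. Thus
$$R^q\nu_r(H)\ge(0.24\,\alpha\lambda)^q/2\ge(1000B)^q.$$
In particular $H$ is nonempty, so $R\le D$. By (4), each known piece contributes at least $-(3b)^q$ to $R^q\nu(H)$. So $R^q\hat\nu(H)\ge B^q$, and Grow continues. ∎

**Lemma 5.5.** *If $|A|\le M$ and $\mathrm{cost}(A)\le L^2B$, then Prune returns $A'$ with $|A'|\le3k$ and $\mathrm{cost}(A')\le L^4B/2$.*

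*Proof.* Let $h_a$ be the total hidden mass in $V_a$, and let $d_a=\mathrm{dist}(a,A_0)$. We claim that
$$|n_a-h_a|\,d_a^q\le k(2b)^q+b^q\le B^q.\tag{6}$$
If $d_a>2D$, the cell is empty and $n_a=h_a=0$. Otherwise the sampling error contributes at most $b^q$. Each known piece contributes at most $(2b)^q$ by Lemma 5.2, because $d_a\le|\xi_r-a|$.

Suppose that $a$ is added to $A'$. Then $n_ad_a^q>(L^3B)^q$, so (6) gives $h_a\ge n_a/2$. Charge $a$ to a hidden piece $r$ with $\nu_r(V_a)\ge n_a/(2k)$. By Lemma 5.2 and (2),
$$|\xi_r-a|\le2L^2B\,(2k/n_a)^{1/q}\le\ell_a/50.$$
If an anchor $a'$ added later were also charged to $r$, then $|a-a'|\le\ell_{a'}/25$, contradicting its addition. So at most $k$ anchors are added.

At the end, every $a\in A$ has $\mathrm{dist}(a,A')\le\min(d_a,\ell_a)$. With (6), this gives $h_a^{1/q}\,\mathrm{dist}(a,A')\le2L^3B$. For hidden $r$, choose a cell with $\nu_r(V_a)\ge m_r/M$. The triangle inequality through $a$ gives
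$$m_r^{1/q}\,\mathrm{dist}(\xi_r,A')\le\frac L{100}\,(2L^2B+2L^3B)\le\frac{L^4B}2.\qquad∎$$

*Proof of Theorem 5.1.* For hidden $r$, some cell $V_a$ of $A_0$ has $\nu_r$-mass at least $m_r/(2k)$. On this cell $|y-a|\le D$. Applying (A1) in the direction of $\xi_r-a$ gives $\mathrm{cost}(A_0)\le D+Lb$. So (3) holds initially, and the three lemmas maintain it.

After the last phase, $\mathrm{cost}(A)\le L^{10}b/2$. Summing the $q$th powers of the bound in Lemma 5.2 over at most $3k$ cells proves the stated inequality.

There are $O(\log(2+D/b))$ phases, each solving at most $M^2\le L^{2q}$ semidefinite programs. By (1), it suffices to know the tensor $\int_{V_a}(y-a)^{\otimes q}d\nu$ to within $b^q/4$ in Frobenius norm. The entries of the integrand are bounded by $D^q$. Hoeffding's inequality and a union bound now give the sample bound. ∎

### 5.2 Labeling the residual

We return to Gaussians. Rescale so that $\sigma=1$, and add independent $\mathcal N(0,I)$ noise to every sample. Now $I\preceq\Sigma_r\preceq2I$, and the separation is unchanged. At the end we subtract $I$ from each estimated covariance and project onto the positive semidefinite cone. This does not increase the error.

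**A bounded domain.** Draw $n_0=O(\varepsilon^{-1}\log k)$ samples, enough to see every component of weight at least $\varepsilon/8$ with probability $0.99$. Choose $D=O\big(\sqrt{d+p\log L+\log(k/\varepsilon)}\big)$ so that, for all $r$,
$$G_r\{|x-\mu_r|>D/6\}\le\min\big(1/(100n_0),\,L^{-12p}\big).$$
Let $X_0$ be a maximal subset of the samples with pairwise distances greater than $D/3$. Let $\Omega$ be the set of points within distance $D$ of $X_0$. With probability $0.98$, we have $|X_0|\le k$, and every mean of weight at least $\varepsilon/8$ is within $D/2$ of $X_0$. In that case
$$G_r(\Omega^c)\le L^{-12p}\qquad\text{whenever }w_r\ge\varepsilon/8.\tag{7}$$

**The invariant.** The algorithm runs one round for each $\eta=1,\frac12,\frac14,\dots$ with $\eta>\varepsilon$. At the start of a round, some components are *fitted*, meaning that they have estimates. We maintain the following.

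> **I($\eta$).** Every fitted component has $w_r\ge\eta/4$ and $e_r\le\eta/100$. Every other component has $w_r\le\eta$.

I(1) holds with nothing fitted. I($\eta$) for some $\eta\le\varepsilon$ implies the conclusion of Theorem 2.2. So it remains to pass from I($\eta$) to I($\eta/2$).

Let $\nu_r=w_rG_r-\hat w_r\hat G_r$ for fitted $r$, where $\hat G_r=\mathcal N(\hat\mu_r,\hat\Sigma_r)$. Let $\nu_r=w_rG_r$ otherwise. The *residual* is $\nu=\sum_r\nu_r$.

The density of $\nu_r$ relative to $G_r$ has $L^2(G_r)$ norm at most $\eta$. For unfitted $r$ this norm is $w_r$. For fitted $r$ we have $e_r\le w_r/25$, so Fact 2.5 bounds it by $3e_r$. Hence, for every function $f$ and every $r$,
$$\int|f|\,d|\nu_r|\le\eta\,\|f\|_{L^2(G_r)}.\tag{8}$$

**Lemma 5.6.** *Assume I($\eta$). We can construct a labeling $\theta(x)=(a(x),S(x))$ of $\Omega$, taking at most $9k^2$ values, such that for every $r$ and every $\lambda>0$,*
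$$|\nu_r|\{x\in\Omega:\rho(\theta_r,\theta(x))\ge\lambda\}\le\eta\,(\rho_0/\lambda)^{2p}.\tag{9}$$

*Proof.* We apply Theorem 5.1 twice to the restriction of $\nu$ to $\Omega$. The fitted components are the known pieces. For (A4), $P$ is the true mixture and $Q$ is the fitted one, both restricted to $\Omega$. When considering component $r$, write $z=x-\mu_r$.

*Means.* Take $Y(x)=x$, $q=2p$ and $A_0=X_0\cup\{\hat\mu_r\}$. The center of a piece is $\hat\mu_r$ if it is fitted, and $\mu_r$ otherwise. By (8) and Facts 2.3(b) and 2.4,
$$\int N(z)^{2p}\,d|\nu_r|\le\eta\,(12\sqrt p)^{2p}.$$
Exchanging $\mu_r$ and $\hat\mu_r$ changes a norm by at most $\eta^{1/q}$. So (A1) holds with $b=13\sqrt p\,\eta^{1/q}$. Theorem 5.1 gives a map $a(x)$ with
$$\int_\Omega|\mu_r-a(x)|^{2p}\,d|\nu_r|\le\eta\,(L^{12}\sqrt p)^{2p}.\tag{10}$$

*Covariances.* Take $Y(x)=(x-a(x))(x-a(x))^T$, $q=p$ and $A_0=\{0\}\cup\{\hat\Sigma_r\}$. The centers are $\hat\Sigma_r$ or $\Sigma_r$, and (A3) holds with radius $D^2$. With $\beta=\mu_r-a(x)$, we have
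$$Y(x)-\Sigma_r=(zz^T-\Sigma_r)+\beta z^T+z\beta^T+\beta\beta^T.$$
Fix a $p$-gauge $N$. We bound $\|N(\cdot)\|_r$ for each term.

- The first term gives at most $144p\,\eta^{1/p}$, by (8) and Facts 2.3(c) and 2.4.
- The last term gives at most $L^{24}p\,\eta^{1/p}$, by (10) and the bound $N(\beta\beta^T)\le|\beta|^2$.
- For the middle terms, first fix a unit vector $e$. The matrix $ez^T$ is Gaussian, with covariance of norm at most 2. So (8) and Facts 2.3(b) and 2.4 give $\int N(ez^T)^{2p}d|\nu_r|\le\eta(9\sqrt p)^{2p}$. The direction of $\beta$ takes at most $3k$ values. Summing over them, and using (2), (10) and Cauchy–Schwarz, bounds each middle term by $L^{13}p\,\eta^{1/p}$.

Thus (A1) holds with $b=L^{25}p\,\eta^{1/p}$. Theorem 5.1 gives a map $S(x)$ with
$$\int_\Omega\|\Sigma_r-S(x)\|_F^p\,d|\nu_r|\le\eta\,(2L^{36}p)^p.$$
Together with (10), this yields $\int_\Omega\rho(\theta_r,\theta(x))^{2p}d|\nu_r|\le\eta\rho_0^{2p}$. Markov's inequality gives (9). ∎

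### 5.3 Refitting

For a pair $\theta$, let $U(\theta,\lambda)=\{x\in\Omega:\rho(\theta(x),\theta)\le\lambda\}$. Figure 2 describes a complete round.

> **Figure 2: One round of Algorithm Learn.**
>
> 1. Compute the labeling of Lemma 5.6.
> 2. For each possible label $\theta$, estimate $\nu(U(\theta,4\rho_0))$ to within $\eta/100$. Call $\theta$ *heavy* if the estimate is at least $\eta/4$.
> 3. Scan first the fitted pairs $(\hat\mu_r,\hat\Sigma_r)$ and then the heavy labels. Keep a pair as a *seed* if it is more than $\Delta/2$ from all earlier seeds.
> 4. For each seed $\theta=(a,S)$, let $F(x)=\big(1,\ x-a,\ (x-a)(x-a)^T-S\big)$. Estimate $\int_{U(\theta,\Delta/2)}F\,d\nu$ to within $\eta/(10^4\Delta^2)$ in Euclidean norm. If the seed is a fitted pair, add $\hat w_r\int F\,d\hat G_r$. Call the result $(T_0,T_1,T_2)$.
> 5. The new estimate for this seed is
> $$\hat w=T_0,\qquad\hat\mu=a+\frac{T_1}{T_0},\qquad\hat\Sigma=\text{the symmetric part of }\ S+\frac{T_2}{T_0}-\frac{T_1T_1^T}{T_0^2}.$$

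**Lemma 5.7.** *The seeds lie within distance $2L\rho_0$ of distinct components, each of weight at least $\eta/8$. Every fitted component has its fitted pair as a seed. Every component of weight greater than $\eta/2$ has a seed.*

*Proof.* Fix a label $\theta$. By (9), the components farther than $2L\rho_0$ from $\theta$ contribute at most $k\eta L^{-2p}\le\eta/100$ in absolute value to $\nu(U(\theta,4\rho_0))$. At most one component $r$ is within that distance. If $\theta$ is heavy, this component exists and contributes more than $\eta/8$. So $w_r\ge\eta/8$ if $r$ is unfitted. If $r$ is fitted, then $w_r\ge\eta/4$ already.

Now let $r$ be unfitted with $w_r>\eta/2$. By (7) and (9), the set $U(\theta_r,2\rho_0)$ has $\nu_r$-mass at least $0.48\eta$. Let $\theta$ be the label of any point of this set. Then $U(\theta,4\rho_0)$ contains the whole set, so $\theta$ is heavy.

Each fitted pair is within distance 1 of its component. Two scanned pairs near the same component are within $4L\rho_0<\Delta/2$ of each other. Two near different components are more than $\Delta/2$ apart. The lemma follows. ∎

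**Lemma 5.8.** *The new estimate for the seed of component $r$ has error at most $\eta/200$.*

*Proof.* Let $\theta=(a,S)$ be the seed, and let $U=U(\theta,\Delta/2)$. Apart from sampling error,
$$(T_0,T_1,T_2)-w_r\int F\,dG_r=\sum_{s\ne r}\int_UF\,d\nu_s-\int_{U^c}F\,d\nu_r .\tag{11}$$

Let $f$ be the inner product of $F$ with a unit vector, and put $\lambda_s=\rho(\theta_s,\theta)$. Expanding $F$ around $\mu_s$ and using $\Sigma_s\preceq2I$ gives $\|f\|_{L^2(G_s)}\le8(1+\lambda_s^2)$. By Cauchy–Schwarz, (8) and Fact 2.4, every set $W$ therefore satisfies
$$\Big|\int_Wf\,d\nu_s\Big|\le24\,(1+\lambda_s^2)\sqrt{\eta\,|\nu_s|(W)}.\tag{12}$$

For $s\ne r$ we have $\lambda_s\ge3\Delta/4$, so $\rho(\theta_s,\theta(x))\ge\lambda_s/3$ on $U$. By (9) and (12), the term for $s$ in (11) has norm at most
$$48\eta\lambda_s^2\,(3\rho_0/\lambda_s)^p\le48\eta\Delta^2(4/L^3)^p .$$
On $\Omega\setminus U$ we have $\rho(\theta_r,\theta(x))\ge\Delta/4$. So (7), (8) and (9) give $|\nu_r|(U^c)\le2\eta(4/L^3)^{2p}$. Since $\lambda_r\le\Delta/4$, the last term of (11) obeys the same bound.

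We have $k\le(\sqrt L/100)^p$, $p\ge44$ and $\Delta^4=p^2L^{88}$. It follows that
$$48k\eta\Delta^2(4/L^3)^p\le\eta/(10^4\Delta^2).$$
Including sampling error, $(T_0,T_1,T_2)$ is thus within $\zeta=\eta/(5000\Delta^2)$ of
$$w_r\,\big(1,\ \beta,\ \Sigma_r-S+\beta\beta^T\big),\qquad\text{where }\beta=\mu_r-a.$$

Since $w_r\ge\eta/8$, we have $T_0\ge w_r/2$. Whenever $|T_i-w_rc|\le\zeta$, it follows that $w_r|T_i/T_0-c|\le2\zeta(1+|c|)$. Here $|\beta|\le\Delta/4$ and $\|\Sigma_r-S+\beta\beta^T\|_F\le\Delta^2/16$. Hence $w_r|\hat\mu-\mu_r|\le\zeta\Delta$, and then $w_r\|\hat\Sigma-\Sigma_r\|_F\le2\zeta\Delta^2$. The new error is at most $4\zeta\Delta^2<\eta/200$. ∎

We can now finish the proof of Theorem 2.2. Lemmas 5.7 and 5.8 establish I($\eta/2$), with the seeded components as the fitted ones.

There are $O(\log(1/\varepsilon))$ rounds. We run each with a failure probability small enough for a union bound. In both calls to Theorem 5.1 we have $b^q\ge\eta>\varepsilon$, so each call uses $(dLD)^{O(p)}\varepsilon^{-2}\,\mathrm{polylog}(1/\varepsilon)$ samples. The function $F$ is bounded by $\mathrm{poly}(d,D,\Delta)$ on $U$, so the same number suffices for Steps 2 and 4. Finally, $L^p=2^{O(t)}k^2$ and $(\log(1/\varepsilon))^{O(t)}\le t^{O(t)}2^{O(t)}/\varepsilon$. This gives the stated sample and time bounds. ∎

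## 6 Applications

### 6.1 Gaussians with separated means

**Corollary 6.1.** *Suppose that $|\mu_r-\mu_s|\ge C'\sigma\big(\sqrt t\,k^{1/t}+\sqrt{\log n}\big)$ for all $r\ne s$, where $C'$ is a large absolute constant. Then, with probability $0.8$, we can classify $n$ samples without error in time $(dkt)^{O(t)}n^{O(1)}$.*

*Proof.* Run Theorem 2.2 on separate samples with $\varepsilon=1/(100kn)$. Assign each of the $n$ points to the nearest estimated mean. With probability $0.99$, all $n$ points come from components that have estimates.

Every estimated mean is within $\sigma/25$ of the true one. So if the least distance between means is $\lambda\sigma$, a given point is misclassified with probability at most $ke^{-\lambda^2/32}$. Since $tk^{2/t}\ge\ln k$, a union bound finishes the proof. ∎

The case $t=1$ contains the Gaussian statement of [KK10, Section 7].

### 6.2 Well-conditioned Gaussians with small overlap

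For well-conditioned components, our separation follows from a purely statistical condition.

**Corollary 6.2.** *Fix $0<\gamma\le1$. Suppose that $(\sigma^2/\kappa)I\preceq\Sigma_r\preceq\sigma^2I$ for all $r$, and that*
$$\int\min(G_r,G_s)\le\exp(-C_\gamma\kappa^2k^\gamma)\qquad\text{for all }r\ne s,$$
*where $C_\gamma$ is a large enough constant. In time $O_\gamma\big((dk)^{O(1/\gamma)}\mathrm{poly}(\kappa/\varepsilon)\big)$, with probability $0.9$, we can find estimates such that $\sum_r\|w_rG_r-\hat w_r\hat G_r\|_1\le\varepsilon$. Here $\hat w_r=0$ for omitted components. The rule $x\mapsto\arg\max_r\hat w_r\hat G_r(x)$ has error within $\varepsilon$ of the Bayes error.*

*Proof.* Take $\sigma=1$, $t=\lceil4/\gamma\rceil$ and $\lambda=C\sqrt t\,k^{1/t}$. If $\rho(\theta_r,\theta_s)<\lambda$, then
$$\mathrm{KL}(G_r\|G_s)\le\tfrac12\kappa|\mu_r-\mu_s|^2+\tfrac12\kappa^2\|\Sigma_r-\Sigma_s\|_F^2\le\kappa^2\lambda^4.$$
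This contradicts the hypothesis, because $\int\min(G_r,G_s)\ge\frac12e^{-\mathrm{KL}(G_r\|G_s)}$ [Tsy09, Lemma 2.6]. So Theorem 2.2 applies.

Fact 2.5, after rescaling, gives $\|w_rG_r-\hat w_r\hat G_r\|_1\le50\kappa e_r$. When the hypothesis of that fact fails, the trivial bound $\|G_r-\hat G_r\|_1\le2$ gives the same inequality. So accuracy $\varepsilon/(50k\kappa)$ suffices. The excess error of the classifier is at most the sum of these $L^1$ errors. ∎

### 6.3 Product distributions on the cube

The rows of the planted partition model have independent 0–1 entries, and the same method applies to samples of this kind.

**Theorem 6.3.** *Consider a mixture of at most $k$ product distributions on $\{0,1\}^d$ whose means satisfy $|\mu_r-\mu_s|\ge2C\sqrt t\,k^{1/t}$. With the samples, time and success probability of Theorem 2.2, we can estimate every component of weight greater than $\varepsilon$, with $|\hat w_r-w_r|+w_r|\hat\mu_r-\mu_r|\le\varepsilon$.*

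*Proof.* Flip each bit with probability $1/4$. This halves the distances between means and puts their coordinates in $[1/4,3/4]$. Run the algorithm of Section 5 with all covariance terms deleted, so that $\rho$ is Euclidean distance and $F(x)=(1,x-a)$. Gaussianity was used in three ways, which we replace as follows.

- For two such product distributions with means at distance $\gamma\le1/25$, we have $\int\hat G^2/G\le e^{16\gamma^2/3}\le1+6\gamma^2$. So (8) still holds.
- Let $z=x-\mu_r$, and let $g$ be a standard Gaussian vector. Symmetrization and Jensen's inequality give $E\psi(z)\le E\psi(\sqrt{\pi/2}\,g)$ for every convex $\psi$. Taking $\psi=N^{2q}$ gives the bound needed for (A1). Taking $\psi$ to be the fourth power of an affine function gives (12).
- We always have $|z|\le\sqrt d$, so $D=6\sqrt d$ gives (7).

The rest of the proof is unchanged. Undoing the flips at most doubles the final error, which is at most $\varepsilon/100$. ∎

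## 7 Limits of Boosting

Our algorithm needs to know the form of a component in order to subtract it. We end by showing that some knowledge of this kind is necessary. The construction is the polynomial correction of [DKS17, DKS18].

We use the following result [DKRS23, Theorem 1.5]. Let $\mathcal B$ be a fixed distribution on $\mathbb R$ whose first $m$ moments agree with those of $\mathcal N(0,1)$. Consider the distribution on $\mathbb R^d$ that is $\mathcal B$ along an unknown direction and independently standard Gaussian on its orthogonal complement. For large $d$, any SQ algorithm that distinguishes it from $\mathcal N(0,I)$ needs $2^{d^{\Omega(1)}}$ queries or a query of accuracy $d^{-\Omega(m)}$.

**Proposition 7.1.** *For every $\lambda\ge1$ and $m\ge1$ there is $w>0$ with the following property. For large $d$, there is a family of mixtures of two $O(1)$-subgaussian distributions, with weights $1-w$ and $w$ and with means at least $\lambda$ apart. Any SQ algorithm that distinguishes this family from $\mathcal N(0,I)$ needs $2^{d^{\Omega(1)}}$ queries or a query of accuracy $d^{-\Omega(m)}$.*

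*Proof.* Let $\phi$ be the standard normal density. Let $\pi$ be the polynomial of degree at most $m$ such that
$$\int_{-1}^1x^j\pi(x)\,dx=\int x^j\big(\phi(x)-\phi(x-\lambda)\big)\,dx\qquad\text{for }0\le j\le m.$$
Put $\phi_1=\phi+\frac w{1-w}\,\pi\,1_{[-1,1]}$. For small $w$, this is a probability density bounded by $2\phi$, so it is $O(1)$-subgaussian. Its mean is $-w\lambda/(1-w)$.

The density $(1-w)\phi_1(x)+w\phi(x-\lambda)$ has the same first $m$ moments as $\phi$. Take it as $\mathcal B$ in the result above. ∎

For subgaussian components, then, the exponent of $d$ must grow as the weight shrinks, however large the fixed separation is. For Gaussian components, Theorem 2.2 shows that it depends only on $k$ and the separation.
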